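\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand*{\dd}{\mathop{}\!\mathrm{d}}
\newcommand*{\ox}{\overline{x}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\W}{\mathbb{W}}
\newcommand*{\X}{\mathbb{X}}
\newcommand*{\EE}{\mathbb{E}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\cP}{\mathcal{P}}
\newcommand*{\cC}{\mathcal{C}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Lipschitz caloric removability and time reversal]{Removable singularities for Lipschitz fractional caloric functions: positive measures, time reversal and semi-additivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

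\begin{abstract}
We prove that, for every $0<s\le 1$, a compact set is removable for Lipschitz solutions of the $s$-fractional heat equation if and only if its capacity defined by positive measures vanishes. For $s\ge 1/2$ this capacity is comparable to the distributional one, and for $s=1/2$ it is comparable to Lebesgue measure, as conjectured by Hern\'andez. For $1/2<s\le1$ we construct a non-removable compact set that is removable for the adjoint equation. When $s=1$ this answers two questions of Mateu, Prat and Tolsa in the negative. We also show that the Lipschitz $s$-caloric capacity is semi-additive if and only if $s=1/2$.
\bigskip

\noindent\textbf{AMS 2020 Mathematics Subject Classification:} 42B20 (primary); 28A12, 35K05 (secondary).
\medskip

\noindent\textbf{Keywords:} Removable singularities, fractional heat equation, capacity, semi-additivity.
\end{abstract}

\maketitle

\section{Introduction}

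\noindent Hern\'andez \cite{H} proved that, for $1/2<s\le 1$, a compact set is removable for regular Lipschitz solutions of the $s$-heat equation exactly when a capacity defined by distributions vanishes. The case $s=1$ is due to Mateu, Prat and Tolsa \cite{MPrT}. Much more is known for bounded analytic and Lipschitz harmonic functions. By the theorems of Tolsa \cite{T} and Volberg \cite{V}, the corresponding capacities can be computed, up to constants, with positive measures; they are described by the $L^2$-boundedness of a singular integral; and they are semi-additive. We show that for $1/2<s\le 1$ the first property holds in the caloric setting, and the other two fail. We also characterize removable sets in the range $0<s\le 1/2$, which was left open in \cite{H}.

Let $n\ge1$ and $0<s\le1$, and write $\ox=(x,t)\in\R^n\times\R$. The operator
\[
\Theta^s:=(-\Delta)^s+\partial_t
\]
has fundamental solution $P_s(x,t)=p_t(x)\chi_{t>0}$, where $p_t$ is the probability density on $\R^n$ with Fourier transform $e^{-t|\xi|^{2s}}$. Put $|\ox|_{p_s}:=\max\{|x|,|t|^{\frac1{2s}}\}$. An \emph{$s$-parabolic cube} $Q$ of side $\ell(Q)$ is a product of $n$ closed intervals of length $\ell(Q)$ and a closed time interval of length $\ell(Q)^{2s}$. The associated BMO norm and Hausdorff measure are denoted by $\|\cdot\|_{\ast,p_s}$ and $\mathcal H^{n+1}_{p_s}$. For $s\neq1/2$, $\partial_t^{\frac1{2s}}$ is the multiplier $|\tau|^{\frac1{2s}}$ in time; for $s>1/2$ it is a constant multiple of the operator used in \cite{H}. For $s=1/2$ it is the usual derivative $\partial_t$.

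A compact set $E\subset\R^{n+1}$ is \emph{removable} if, for every open $\Omega$, every $f:\R^{n+1}\to\R$ with
\begin{equation}\label{class}
\|\nabla_xf\|_\infty<\infty,\qquad \|\partial_t^{\frac1{2s}}f\|_{\ast,p_s}<\infty,
\end{equation}
and $\Theta^sf=0$ in $\Omega\setminus E$ satisfies $\Theta^sf=0$ in $\Omega$. For $s\le1/2$ the operator $(-\Delta)^s$ is not defined on general functions of linear growth, so in that range we also ask $f$ to be bounded. The \emph{Lipschitz $s$-caloric capacity} is
\[
\Gamma_{\Theta^s}(E):=\sup\big\{|\langle T,1\rangle| : \supp T\subset E,\ \|\nabla_xP_s\ast T\|_\infty\le1,\ \|\partial_t^{\frac1{2s}}P_s\ast T\|_{\ast,p_s}\le1\big\},
\]
where $T$ ranges over distributions. Allowing only positive measures gives $\Gamma_{\Theta^s,+}(E)$. For $s\ge1/2$ we also use the plain Lipschitz seminorm
\[
[f]:=\sup_{\ox\ne\ox'}\frac{|f(\ox)-f(\ox')|}{|\ox-\ox'|_{p_s}},
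\]
and we define $\Lambda(E)$ and $\Lambda_+(E)$ in the same way, with the single normalization $[P_s\ast T]\le1$.

Our first result, proved in \S\ref{sec2} and \S\ref{sec3}, strengthens the main theorem of \cite{H} and extends it to all $s$.

\begin{thm*}
Let $0<s\le1$ and let $E\subset\R^{n+1}$ be compact. Then
\[
E\text{ is removable}\iff\Gamma_{\Theta^s}(E)=0\iff\Gamma_{\Theta^s,+}(E)=0 .
\]
Moreover:
\begin{enumerate}
\item[1.] If $s>1/2$, then $\Gamma_{\Theta^s}(E)\approx\Gamma_{\Theta^s,+}(E)\approx\Lambda(E)=\Lambda_+(E)$. The removable sets do not change if \eqref{class} is weakened to $[f]<\infty$.
\item[2.] If $s=1/2$, these four capacities are comparable to the Lebesgue measure $|E|$.
\item[3.] If $s<1/2$, then $E$ is removable if and only if it has empty interior.
\end{enumerate}
\end{thm*}

Statement 2 was conjectured in \cite{H} and again in \cite{H2}, by analogy with Uy's theorem \cite{U}. The closest result to statement 1 that we know is due to Mart\'in-Ag\"uera and Prat \cite{MaPr}. They treat \emph{bounded} solutions, for which the relevant kernel $P_s$ is positive. They show that the distributional and positive capacities of $\Theta^s$ and of its adjoint all coincide and are subadditive; see also \cite{HMPr}. Our kernel $\nabla_xP_s$ changes sign. We replace a potential by its least supercaloric majorant, which does not increase the Lipschitz constant. The use of obstacle problems for removability goes back at least to Kilpel\"ainen and Zhong \cite{KZ}; see \cite{BESS} for H\"older solutions of parabolic equations.

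Now let $s>1/2$. For a compactly supported measure $\mu$ put
\[
\cP\mu:=\nabla_xP_s\ast\mu,\qquad \cP^\ast\mu:=(\nabla_xP_s)(-\,\cdot)\ast\mu,\qquad \|\mu\|_G:=\sup_Q\frac{|\mu|(Q)}{\ell(Q)^{n+1}} .
\]
Let $\Sigma(E)$ be the set of positive measures on $E$ with $\|\mu\|_G\le1$, and let $\widetilde\Gamma_{\Theta^s,+}(E)$ be the supremum of $\mu(E)$ over $\mu\in\Sigma(E)$ with $\|\cP\mu\|_\infty\le1$ and $\|\cP^\ast\mu\|_\infty\le1$. This is the capacity that \cite{MPrT,H} describe by $L^2$-boundedness. For $s=1$, the introduction of \cite{MPrT} raises two questions. Do $\Gamma_{\Theta^s}$ and $\widetilde\Gamma_{\Theta^s,+}$ have the same null sets? Are the removable sets for the heat equation and for its adjoint the same? For corner-like Cantor sets, $\Gamma_{\Theta^s,+}\approx\widetilde\Gamma_{\Theta^s,+}$ is proved in \cite{H2}. In \S\ref{sec4} and \S\ref{sec5} we show that both answers are negative in general.

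\begin{thm*}
Let $1/2<s\le1$. There is a non-removable compact set $E\subset\R^{n+1}$ with $0<\mathcal H^{n+1}_{p_s}(E)<\infty$ such that:
\begin{enumerate}
\item[1.] The reflected set $\{(x,-t):(x,t)\in E\}$ is removable, and $\widetilde\Gamma_{\Theta^s,+}(E)=0$.
\item[2.] For every $\eps>0$, $E$ is the union of two compact sets, each of capacity $\Gamma_{\Theta^s}$ less than $\eps$.
\item[3.] $E$ is the union of an $\mathcal H^{n+1}_{p_s}$-null set and an increasing sequence of removable compact sets.
\end{enumerate}
\end{thm*}

Time reflection is an isometry, so for $s>1/2$ removability cannot be characterized in terms of the parabolic metric on $E$ alone. The set is built from slabs whose past face is flat and whose future face has a corrugation of small relative height $\delta$. The corrugation affects $\cP\mu$ only on a thin part of the slab, but it affects $\cP^\ast\mu$ on the whole slab. We accumulate this difference over many scales. Statement 2, together with \S\ref{sec3}, gives our last result.

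\begin{thm*}
The estimate $\Gamma_{\Theta^s}(E_1\cup E_2)\lesssim\Gamma_{\Theta^s}(E_1)+\Gamma_{\Theta^s}(E_2)$ holds for all compact sets if and only if $s=1/2$.
\end{thm*}

\textit{About the notation}: The constants $C$, $c_0$ and those implicit in $\lesssim$ and $\approx$ depend only on $n$ and $s$, unless we say otherwise. Laplacians act on $x$, cubes are $s$-parabolic, and distributions are real. A density is identified with the measure it defines, and $u^+:=\max\{u,0\}$.

\section{Positive measures. Removable singularities for \texorpdfstring{$s>1/2$}{s>1/2}}\label{sec2}

Fix $s\in(1/2,1]$ and define
\begin{align*}
\gamma(E)&:=\sup\{\mu(E):\mu\in\Sigma(E),\ \|\cP\mu\|_\infty\le1\},\\
\gamma^\ast(E)&:=\sup\{\mu(E):\mu\in\Sigma(E),\ \|\cP^\ast\mu\|_\infty\le1\}.
\end{align*}
We use two known results, \cite[Theorems 2.1 and 4.3]{H} (see \cite{MPrT} for $s=1$): for every $f$ satisfying \eqref{class} and every compact $E$,
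\begin{equation}\label{known}
[f]\lesssim\|\nabla_xf\|_\infty+\|\partial_t^{\frac1{2s}}f\|_{\ast,p_s},\qquad\qquad \Gamma_{\Theta^s,+}(E)\approx\gamma(E).
\end{equation}
The first lemma contains versions of the growth and localization estimates of \cite[\S3]{H}. We include the proof because only $[f]<\infty$ is assumed.

\begin{lem}\label{lemloc}
\begin{enumerate}
\item[1.] If $\mu$ is a positive compactly supported measure, then $\|\mu\|_G\lesssim[P_s\ast\mu]$.
\item[2.] If $[f]<\infty$ and $\varphi\in\cC_c^\infty(\R^{n+1})$, then $[P_s\ast(\varphi\,\Theta^sf)]<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u:=P_s\ast\mu$, and let $Q$ have side $\ell$ and center $\ox_Q=(x_Q,t_Q)$. Take $\psi\ge\chi_Q$ by translating and dilating a fixed bump function. Then $(-\Delta)^s\psi-\partial_t\psi$ has integral zero, vanishes unless $|t-t_Q|\lesssim\ell^{2s}$, and is bounded by $C\ell^n(\ell+|x-x_Q|)^{-n-2s}$. Since $2s>1$,
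\begin{align*}
\mu(Q)&\le\int\big(u-u(\ox_Q)\big)\big((-\Delta)^s\psi-\partial_t\psi\big)\dd\ox\\
&\lesssim[u]\,\ell^{n+2s}\int_{\R^n}(\ell+|x|)^{1-n-2s}\dd x\approx[u]\,\ell^{n+1}.
\end{align*}

For 2, the product rule gives $\Theta^s(\varphi f)=\varphi\,\Theta^sf+F$, with $F:=f\,\Theta^s\varphi-I_s$. Here $I_1:=2\nabla_xf\cdot\nabla_x\varphi$ and, for $s<1$,
\[
I_s(x,t):=c_{n,s}\int_{\R^n}\frac{(f(x,t)-f(y,t))(\varphi(x,t)-\varphi(y,t))}{|x-y|^{n+2s}}\dd y .
\]
The function $F$ is bounded, vanishes outside a bounded time interval, and is $O(|x|^{-n-2s})$ at infinity, where it equals $(-\Delta)^s(\varphi f)$. Taking Fourier transforms, $P_s\ast(\varphi\,\Theta^sf)=\varphi f-P_s\ast F$. Clearly $[\varphi f]<\infty$. By scaling, $\|\nabla p_r\|_1\lesssim r^{-\frac1{2s}}$ and $\|p_{r+h}-p_r\|_1\lesssim\min\{1,h/r\}$. Hence $P_s\ast F$ and $\nabla_xP_s\ast F$ are bounded, and the time increments of $P_s\ast F$ of step $h\le1/2$ are $O(h\log\frac1h)$. So $[P_s\ast F]<\infty$.
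\end{proof}

The next lemma is the main step. We solve the obstacle problem in discrete time; the same discretization is used in \cite{MaPr} to construct equilibrium potentials. The bound $g\le T^+$ is an inequality of Lewy--Stampacchia type.

\begin{lem}\label{lemobs}
For every $T\in\cC_c^\infty(\R^{n+1})$ there is a function $g$ such that
\[
0\le g\le T^+,\qquad \int g\ge\int T,\qquad [P_s\ast g]\le[P_s\ast T].
\]
\end{lem}

\begin{proof}
Put $S_rf(x,t):=\int p_r(y)f(x-y,t-r)\dd y$. These operators form a semigroup, preserve order, and increase neither $\|\cdot\|_\infty$ nor $[\,\cdot\,]$. If $f$ is bounded, continuous and vanishes for $t\le t_0$, then $P_s\ast f=\int_0^\infty S_rf\dd r$. Fix $t_0$ such that $T$ vanishes for $t\le t_0$, and let $u:=P_s\ast T$. For $h>0$ set $A_h:=h^{-1}\int_0^hS_r\dd r$, so that $u-S_hu=hA_hT$.

Define $v_0:=u$ and $v_{k+1}:=\max\{u,S_hv_k\}$. By induction, the sequence increases, vanishes for $t\le t_0$, and satisfies $\|v_k\|_\infty\le\|u\|_\infty$ and $[v_k]\le[u]$. Its limit $v$ has the same bounds, and $v=\max\{u,S_hv\}$. Let
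\[
g_h:=\frac{v-S_hv}{h}=\frac{(u-S_hv)^+}{h}.
\]
Since $v\ge u$, we have $0\le g_h\le(A_hT)^+\le A_h(T^+)$. Moreover,
\[
P_s\ast g_h=\frac1h\int_0^\infty(S_rv-S_{r+h}v)\dd r=A_hv\ge A_hu=P_s\ast A_hT .
\]
In particular $[P_s\ast g_h]=[A_hv]\le[u]$. Integrate the last display in $x$, at a time later than the supports of $g_h$ and $A_hT$. This gives $\int g_h\ge\int A_hT=\int T$.

As $h\to0$, $A_h(T^+)\to T^+$ in $L^1$. So along some sequence $h\to0$ the functions $g_h$ converge weakly in $L^1$ to a function $g$ with $0\le g\le T^+$ and $\int g\ge\int T$. The potentials converge as distributions, and hence $[P_s\ast g]\le[u]$.
\end{proof}

\begin{thm}\label{thmpos}
Let $1/2<s\le1$ and let $E$ be compact. Then
\[
\Lambda(E)=\Lambda_+(E)\approx\Gamma_{\Theta^s}(E)\approx\Gamma_{\Theta^s,+}(E)\approx\gamma(E).
\]
If these quantities are positive, $E$ is not removable. If they vanish, $E$ is removable, even for the class of all $f$ with $[f]<\infty$.
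\end{thm}

\begin{proof}
Let $T$ be admissible for $\Lambda(E)$, with $\langle T,1\rangle\ge0$. Mollify it by a smooth probability density supported in the ball of radius $\eps\le1$, and apply Lemma \ref{lemobs}. We obtain $g_\eps\ge0$, supported in the closed $\eps$-neighborhood of $E$, with $\int g_\eps\ge\langle T,1\rangle$ and $[P_s\ast g_\eps]\le1$. By Lemma \ref{lemloc} the masses are bounded. A weak limit as $\eps\to0$ is a positive measure $\mu$ on $E$ with $\mu(E)\ge\langle T,1\rangle$ and $[P_s\ast\mu]\le1$. Thus $\Lambda=\Lambda_+$. By \eqref{known} and Lemma \ref{lemloc},
\[
\gamma(E)\lesssim\Gamma_{\Theta^s,+}(E)\le\Gamma_{\Theta^s}(E)\lesssim\Lambda(E)=\Lambda_+(E)\lesssim\gamma(E).
\]

If $\mu\neq0$ is admissible for $\Gamma_{\Theta^s,+}(E)$, then $P_s\ast\mu$ shows that $E$ is not removable. Conversely, suppose that $\Lambda(E)=0$, $[f]<\infty$ and $\Theta^sf=0$ in $\Omega\setminus E$. For $\varphi\in\cC_c^\infty(\Omega)$, the distribution $\varphi\,\Theta^sf$ is supported on $E$. By Lemma \ref{lemloc} a positive multiple of it is admissible for $\Lambda(E)$. Hence $\langle\Theta^sf,\varphi\rangle=0$.
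\end{proof}

\section{Removable singularities for \texorpdfstring{$0<s\le 1/2$}{s at most 1/2}}\label{sec3}

We start with $s=1/2$. Here cubes are Euclidean, and we write $\|\cdot\|_\ast$ for the BMO norm.

\begin{lem}\label{lembmo}
If $f$ is bounded, then $\|\Theta^{1/2}f\|_\ast\lesssim\|\nabla_xf\|_\infty+\|\partial_tf\|_\ast$.
\end{lem}

\begin{proof}
Assume that the right side is at most $1$. By mollification we may take $f$ smooth with bounded derivatives. By translation and scaling, it suffices to bound the mean oscillation of $F:=(-\Delta)^{1/2}f$ on $Q=[0,1]^{n+1}$. Fix $\phi\in\cC_c^\infty((0,1)^n)$ with integral $1$, and put $a(t):=\int F(x,t)\phi(x)\dd x$. The spatial Riesz transforms map $L^\infty(\R^n)$ to $\mathrm{BMO}(\R^n)$, so
\[
\int_{[0,1]^n}|F(x,t)-a(t)|\dd x\lesssim1\qquad\text{for every }t.
\]
The function $(-\Delta)^{1/2}\phi$ has integral zero and is $O((1+|x|)^{-n-1})$. If $m$ is the mean of $\partial_tf$ on $Q$, then $a'(t)=\int(\partial_tf-m)(-\Delta)^{1/2}\phi\dd x$. Therefore
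\[
\int_0^1|a'(t)|\dd t\lesssim\sum_{k\in\mathbb Z^n}\frac{1}{(1+|k|)^{n+1}}\int_{Q+(k,0)}|\partial_tf-m|\lesssim\sum_{k\in\mathbb Z^n}\frac{\log(2+|k|)}{(1+|k|)^{n+1}}\lesssim1,
\]
and so $\int_Q|F-a(0)|\lesssim1$.
\end{proof}

\begin{thm}\label{thmhalf}
Let $s=1/2$ and let $E$ be compact. Then $\Gamma_{\Theta^s}(E)$, $\Gamma_{\Theta^s,+}(E)$, $\Lambda(E)$ and $\Lambda_+(E)$ are comparable to $|E|$. In particular they are semi-additive. The set $E$ is removable if and only if $|E|=0$.
\end{thm}

\begin{proof}
For the comparability it suffices to prove $\Gamma_{\Theta^s}(E)\lesssim|E|\lesssim\Lambda_+(E)$.

Suppose that $F\in\mathrm{BMO}$ vanishes outside a bounded open set $U$. The maximal dyadic cubes $Q$ with $|Q\cap U|>2^{-n-2}|Q|$ cover $U$, have total measure at most $2^{n+2}|U|$, and satisfy $|Q\cap U|\le|Q|/2$. As $F$ vanishes on half of each of them, $\int_Q|F|\le3\|F\|_\ast|Q|$. Thus $\|F\|_1\lesssim\|F\|_\ast|U|$. Now let $T$ be admissible for $\Gamma_{\Theta^s}(E)$ and $U\supset E$. Let $F$ be a mollification of $T$ supported in $U$. Lemma \ref{lembmo}, applied to $P_s\ast F$, gives $\|F\|_\ast\lesssim1$. Hence $|\langle T,1\rangle|\le\|F\|_1\lesssim|U|$, and the first inequality follows.

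For the second we use the duality argument of Uy \cite{U} and Davie--{\O}ksendal \cite{DO}. Assume $|E|>0$ and put $\mathcal Rh:=(\nabla_x,\partial_t)P_{s}\ast h$. Its symbol $i(\xi,\tau)/(|\xi|+i\tau)$ is bounded. Since $P_{1/2}=c_nt^+(|x|^2+t^2)^{-\frac{n+1}2}$, away from the origin its kernel is a function $k$ with $|k(\ox)|\lesssim|\ox|^{-n-1}$, and $|\nabla k(\ox)|\lesssim|\ox|^{-n-2}$ for $t\ne0$. Consequently
\[
\int_{|\ox|>2|\ox'|}|k(\ox-\ox')-k(\ox)|\dd\ox\lesssim1+\int_{|\ox|>2|\ox'|,\ |t|\le|\ox'|}\frac{\dd\ox}{|\ox|^{n+1}}\lesssim1 .
\]
By the Calder\'on--Zygmund theorem \cite[Ch.~II]{St}, there is $C_1=C_1(n)$ with $|\{|\mathcal R^\ast F|>\lambda\}|\le C_1\|F\|_1/\lambda$ for all $F\in L^1\cap L^2$ and $\lambda>0$.

The set $\mathcal K:=\{h:0\le h\le\chi_E,\ \int h\ge|E|/2\}$ is convex and weakly compact in $L^2$. Suppose that $\mathcal R(\mathcal K)$ misses the closed convex set $\{G\in L^2:\|G\|_\infty\le2C_1\}$. By the Hahn--Banach theorem there is a nonzero vector field $F\in L^2$ with
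\[
2C_1\|F\|_1<\int h\,\mathcal R^\ast F\qquad\text{for all }h\in\mathcal K .
\]
In particular $F\in L^1$. The indicator of $E\cap\{|\mathcal R^\ast F|\le2C_1\|F\|_1/|E|\}$ belongs to $\mathcal K$ and violates this inequality. So some $h\in\mathcal K$ has $\|\mathcal Rh\|_\infty\le2C_1$, and $\Lambda_+(E)\gtrsim|E|$.

If $|E|>0$, the bounded Lipschitz function $P_s\ast h$ shows that $E$ is not removable. If $|E|=0$, then $E$ is removable, because $\Theta^sf$ is locally integrable by Lemma \ref{lembmo}.
\end{proof}

\begin{thm}\label{thmsmall}
Let $0<s<1/2$ and let $E$ be compact. If $E$ has empty interior, it is removable and $\Gamma_{\Theta^s}(E)=0$. Otherwise it is not removable and $\Gamma_{\Theta^s,+}(E)>0$. The capacity $\Gamma_{\Theta^s}$ is not semi-additive.
\end{thm}

\begin{proof}
Take $\psi_0\in\cC_c^\infty(\R^{n+1})$ equal to $1$ near the origin, and put $\psi(\xi,\tau):=\psi_0(\xi,\tau)-\psi_0(2\xi,2^{2s}\tau)$. Let $L_j$ be the multiplier $\psi(2^{-j}\xi,2^{-2sj}\tau)$. We claim that, for bounded $f$ and $j\in\mathbb Z$,
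\begin{equation}\label{LP}
\|L_j\Theta^sf\|_\infty\lesssim2^{-(1-2s)j}\big(\|\nabla_xf\|_\infty+\|\partial_t^{\frac1{2s}}f\|_{\ast,p_s}\big).
\end{equation}
By scaling we may take $j=0$. A partition of unity gives $\psi=\sum_{i=1}^n\xi_i\psi_i+|\tau|^{\frac1{2s}}\psi_{n+1}$, where the $\psi_i$ are test functions and $\psi_{n+1}$ vanishes near $\{\tau=0\}$. Their kernels are Schwartz functions. The last one has integral zero, so convolution with it maps BMO to $L^\infty$. This bounds $\|L_0f\|_\infty$. If $\phi$ is a Schwartz function with $\widehat\phi=1$ near $\supp\psi$, then $L_0\Theta^sf=\Theta^s\phi\ast L_0f$ and $\Theta^s\phi\in L^1$. This proves \eqref{LP}.

Summing over $j\ge1$, we see that $\Theta^sf$ is continuous when $f$ is bounded and satisfies \eqref{class}, because the remaining low-frequency part is smooth. So compact sets with empty interior are removable. If $T$ is admissible for $\Gamma_{\Theta^s}(E)$, apply \eqref{LP} to the potentials of its mollifications to get $\|L_jT\|_\infty\lesssim2^{-(1-2s)j}$. Thus $T$ is continuous, and it vanishes if $E$ has empty interior. Since $T$ has compact support, $T=\sum_{j\in\mathbb Z}L_jT$. By Bernstein's inequality,
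\begin{equation}\label{holder}
|T(x,t)-T(x',t)|\lesssim\sum_{j\in\mathbb Z}2^{-(1-2s)j}\min\{1,2^j|x-x'|\}\lesssim|x-x'|^{1-2s}.
\end{equation}

If $E$ has interior points, take a nonzero test function $\varphi\ge0$ supported in $E$. Then $P_s\ast\varphi$ is bounded together with all its derivatives, so it satisfies \eqref{class}. Hence $E$ is not removable and $\Gamma_{\Theta^s,+}(E)>0$.

Finally, cut $[0,1]^{n+1}$ into $2m$ equal closed slabs in the variable $x_1$. Let $E_1$ and $E_2$ be the unions of the odd and of the even slabs. By \eqref{holder}, $\Gamma_{\Theta^s}(E_i)\lesssim m^{-(1-2s)}\to0$, while $E_1\cup E_2$ is a fixed set of positive capacity.
\end{proof}

\section{Potentials of rapidly oscillating densities}\label{sec4}

From now on $1/2<s\le1$ and $\alpha:=2s$. We compute the potentials of densities that oscillate at widely separated scales. This will let us realize martingales as potentials, in the spirit of Bourgain's transference argument \cite{B}.

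Let $\mathbb T:=\R/2\pi\mathbb Z$, with normalized measure $\dd y$, and let $\W:=\mathbb T\times\R$, with points $w=(y,\tau)$. Define
\[
q(y,\tau):=\chi_{\tau>0}\sum_{m\ne0}e^{imy-|m|^\alpha\tau},\qquad KB:=\partial_yq\ast B,\qquad K^\ast B:=(\partial_yq)(-\,\cdot)\ast B,
\]
with convolution on $\W$. From the series, and since $\alpha>1$,
\begin{equation}\label{qest}
\|q(\cdot,\tau)\|_{L^\infty(\mathbb T)}+\|q(\cdot,\tau)\|^2_{L^2(\mathbb T)}\lesssim\tau^{-1/\alpha},\qquad \|q\|^2_{L^2(\W)}=\sum_{m\ne0}\frac1{2|m|^\alpha}<\infty .
\end{equation}
Up to a constant, $\partial_yq(\cdot,\tau)$ is the periodization of the derivative of the one-dimensional kernel $p_\tau$. Its $L^1(\mathbb T)$ norm is therefore $O(\tau^{-1/\alpha})$, and by the series it decays exponentially for large $\tau$. So $\partial_yq\in L^1(\W)$, and $K,K^\ast$ are bounded on $L^\infty(\W)$. On $L^2(\W)$ they are adjoint to each other and have norm at most $1$, since on the $m$-th mode their symbols are bounded by $|m|^{1-\alpha}$. They annihilate functions independent of $y$, and send functions even in $y$ to functions odd in $y$. On functions of several variables, $K$ and $K^\ast$ always act on the last $\W$-variable.

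Fix $\rho>0$. For $\ell>0$ put $h:=\ell/\rho$ and $\tau_j:=(t-jh)/\ell^\alpha$, $j\in\mathbb Z$. Define
\[
w_\ell(x,t):=(x_1/\ell,\tau_j)\in\W\qquad\text{when }\ -h/2\le t-jh<h/2 .
\]
For a function $B$ on $\R^{n+1}\times\W$ write
\[
B^\ell(\ox):=B(\ox,w_\ell(\ox)),\qquad \overline B(\ox):=\int_\W B(\ox,w)\dd w .
\]
Note that $h/\ell^\alpha\to\infty$ as $\ell\to0$. If $B$ has compact support and $\ell$ is small, then $B^\ell(\ox)=\sum_jB(\ox,x_1/\ell,\tau_j)$, with at most one nonzero term. In particular $B^\ell$ is as smooth as $B$. Let $e_1$ be the first coordinate vector of $\R^n$.

\begin{lem}\label{lemone}
Let $B\in\cC_c(\R^{n+1}\times\W)$. As $\ell\to0$ the following hold.
\begin{enumerate}
\item[1.] $\ell^{1-\alpha}\int B^\ell\to\rho\int\overline B$.
\item[2.] If $B$ is smooth, then $\big\|\cP(\ell^{1-\alpha}B^\ell-\rho\overline B)-(KB)^\ell e_1\big\|_\infty\to0$. The same holds with $\cP^\ast$ and $K^\ast$.
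\item[3.] If $0\le B\le\chi_{0\le\tau\le2}$, then $\limsup\|\ell^{1-\alpha}B^\ell\|_G\le\max\{6,\|\rho\overline B\|_G\}$.
\end{enumerate}
\end{lem}

\begin{proof}
A change of variables gives
\[
\ell^{1-\alpha}\int B^\ell=\rho\iint h\sum_jB(x,jh+\ell^\alpha\tau,x_1/\ell,\tau)\dd x\dd\tau .
\]
The Riemann sums in time converge uniformly, and the periodic variable $x_1/\ell$ averages out. This proves 1.

In the proof of 2, constants may depend on $B$ and $\rho$. Write
\[
B(x,t,y,\tau)=\sum_{m\in\mathbb Z}\int_{\R^n}\beta_m(\xi,t,\tau)e^{i\xi\cdot x+imy}\dd\xi .
\]
The coefficients vanish for $(t,\tau)$ outside a fixed compact set, and $|\beta_m|+|\partial_t\beta_m|\le D(\xi,m)$ with $D$ rapidly decreasing. With $\omega:=me_1+\ell\xi$, we have
\begin{align*}
\cP(\ell^{1-\alpha}B^\ell)(x,t)&=\sum_m\int_{\R^n}e^{i\xi\cdot x+imx_1/\ell}J_m(\xi,t)\dd\xi,\\
J_m(\xi,t)&:=i\omega\int_0^\infty e^{-v|\omega|^\alpha}\sum_j\beta_m(\xi,t-\ell^\alpha v,\tau_j-v)\dd v .
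\end{align*}
For each $v$, at most one term of the last sum is nonzero.

For $m=0$, the substitution $\tau=\tau_j-v$ gives
\[
J_0=i\rho\,\xi\int_\R h\sum_jF_\tau(jh+\ell^\alpha\tau)\dd\tau,\qquad F_\tau(r):=\chi_{r<t}\,e^{-(t-r)|\xi|^\alpha}\beta_0(\xi,r,\tau).
\]
The total variation of $F_\tau$ is $O(D(\xi,0))$, uniformly in $t$. So the Riemann sum differs from $\int F_\tau$ by $O(hD(\xi,0))$. Hence the mode $m=0$ contributes $\cP(\rho\overline B)+O(\ell)$.

For $m\ne0$, let $J'_m$ be obtained from $J_m$ by replacing $\omega$ by $me_1$ and $t-\ell^\alpha v$ by $t$. If $\ell|\xi|\le1/2$, the segment from $\omega$ to $me_1$ stays at distance at least $1/2$ from the origin, and the mean value theorem gives $|J_m-J_m'|\lesssim(\ell|\xi|+\ell^\alpha)D$. If $\ell|\xi|>1/2$, we use $|J_m'|\le D$ and $|J_m|\lesssim|\omega|\ell^{-\alpha}D$; by the rapid decay of $D$, these frequencies contribute $O(\ell)$ in total. So, up to a uniform error $O(\ell)$, the modes $m\neq0$ contribute
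\[
\sum_{m\ne0}\int e^{i\xi\cdot x+imx_1/\ell}J'_m\dd\xi=e_1\sum_jKB(\ox,x_1/\ell,\tau_j).
\]
We have $|KB(\ox,y,\tau)|\lesssim e^{-|\tau|}$, and the spacing of the $\tau_j$ tends to infinity. So the last sum differs from $(KB)^\ell(\ox)$ by a quantity tending uniformly to $0$. Reversing time gives the adjoint statement.

For 3, let $Q$ have side $r$ and put $\mu:=\ell^{1-\alpha}B^\ell$. If $r\le\ell$, then $\mu(Q)\le\ell^{1-\alpha}r^{n+\alpha}\le r^{n+1}$. In general, $Q$ meets at most $r^\alpha/h+2$ of the strips $\{0\le\tau_j\le2\}$, and each contributes at most $2\ell r^n$. Hence
\[
\mu(Q)\le2\rho r^{n+\alpha}+4\ell r^n\le6r^{n+1}\qquad\text{if }\ \ell\le r\le r_0:=\rho^{-\frac1{\alpha-1}} .
\]
By 1, applied to products of $B$ with continuous functions of $\ox$, the measures $\mu$ converge weakly to $\rho\overline B$. They are positive and supported in a fixed compact set, and the limit is absolutely continuous. So their distribution functions converge uniformly, and $\mu(Q)-\rho\int_Q\overline B\to0$ uniformly in $Q$. This covers $r>r_0$.
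\end{proof}

We now iterate. Let $\X_k:=\R^{n+1}\times\W^k$, with points $(\ox,w_1,\dots,w_k)$. Given $\rho_0>0$ and scales $\ell_1,\dots,\ell_{N+1}$, put $\rho_k:=\ell_k^{1-\alpha}$. Let $w_k(\ox)$ be the map $w_\ell(\ox)$ for the parameters $(\rho,\ell)=(\rho_{k-1},\ell_k)$. For a function $B$ on $\X_k$ write
\[
B^\sharp(\ox):=B(\ox,w_1(\ox),\dots,w_k(\ox)).
\]
Below, $o(1)$ is a quantity that is smaller in modulus than any prescribed positive number once the scales are \emph{sufficiently separated}: $\ell_1$ is small enough, $\ell_2$ is small enough depending on $\ell_1$, and so on. Finitely many requirements of this kind can be met simultaneously. The functions on $\X_k$ are always fixed before the scales.

\begin{lem}\label{lemmany}
Let $B\in\cC_c^\infty(\X_{N+1})$. For $0\le k\le N+1$, let $B_k$ be the function on $\X_k$ obtained by integrating out $w_{k+1},\dots,w_{N+1}$.
\begin{enumerate}
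\item[1.] For $F\in\cC_c(\X_k)$, we have $\rho_k\int F^\sharp=\rho_0\int_{\X_k}F+o(1)$.
\item[2.] Uniformly on $\R^{n+1}$, and likewise with $\cP^\ast$ and $K^\ast$,
\[
\cP(\rho_{N+1}B^\sharp-\rho_0B_0)=e_1\sum_{k=1}^{N+1}(KB_k)^\sharp+o(1).
\]
\end{enumerate}
Assume also that, for $1\le k\le N+1$, $0\le B_k\le1$ and $B_k=0$ unless $w_k\in\mathbb T\times[0,2]$. Then:
\begin{enumerate}
\item[3.] $\|\rho_{N+1}B^\sharp\|_G\le\max\{6,\|\rho_0B_0\|_G\}+o(1)$.
\item[4.] The set $E':=\supp B^\sharp$ is covered by a finite family $\mathcal Q$ of cubes of side $\ell_{N+1}$ such that, for each upper semicontinuous $\Phi:\X_N\to[0,\infty)$,
\[
\sum_{Q\in\mathcal Q}\ell(Q)^{n+1}\sup_{Q\cap E'}\Phi^\sharp\le2\rho_0\int_{\supp B_N}\Phi+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
With $\ell_1,\dots,\ell_{k-1}$ fixed, apply Lemma \ref{lemone} with $\rho=\rho_{k-1}$ to
\[
(\ox,w)\mapsto B_k(\ox,w_1(\ox),\dots,w_{k-1}(\ox),w).
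\]
Its integral in $w$ is $B_{k-1}^\sharp$. Induction on $k$ gives 2 and 3, and the same argument for $F$ gives 1.

For 4, put $\ell:=\ell_{N+1}$ and $h:=\ell/\rho_N$. Tile $\R^{n+1}$ by the boxes $\ell(i+[0,1]^n)\times[jh,(j+1)h]$, of volume $\ell^{n+1}/\rho_N$. The part of a box where $t\le jh+2\ell^\alpha$ consists of two cubes of side $\ell$. Let $\mathcal Q$ be the family of such cubes that meet $E'$; it covers $E'$. Each map $w_k$ is continuous on the closed set where it takes values in $\mathbb T\times[0,2]$. Hence these maps are continuous on $E'$, and $(\ox,w_1(\ox),\dots,w_N(\ox))\in\supp B_N$ for $\ox\in E'$. Take $F\in\cC_c(\X_N)$ with $F\ge\Phi\chi_{\supp B_N}$. The sum in 4 is at most $2\rho_N$ times an upper Riemann sum of $F^\sharp$. By 1, it is at most $2\rho_0\int F+o(1)$. By upper semicontinuity, $\int F$ can be taken arbitrarily close to $\int_{\supp B_N}\Phi$.
\end{proof}

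\section{The non-comparability of \texorpdfstring{$\Gamma_{\Theta^s}$ and $\widetilde\Gamma_{\Theta^s,+}$}{the capacities}. Failure of semi-additivity}\label{sec5}

\subsection{A corrugated slab}
Let $0<\eta\le\delta\le1/4$, and let $\phi\ge0$ be a test function supported in $(0,\eta)$ with integral $1$. For $a,\theta\in[0,1]$ define
\[
H(y):=a(1+\theta\delta\cos y),\qquad b_{a,\theta}(y,\tau):=\int_0^{H(y)}\phi(\tau-v)\dd v .
\]
The function $b=b_{a,\theta}$ is smooth in $(a,\theta,y,\tau)$ and even in $y$. It satisfies
\begin{equation}\label{bprop}
\chi_{\eta\le\tau\le H(y)}\le b\le\chi_{0\le\tau\le H(y)+\eta},\qquad \int_\W b=\int_{\mathbb T}H=a .
\end{equation}
Put $\nu:=1-1/\alpha>0$. The construction rests on the extra factor $\delta^\nu$ in the second estimate below.

\begin{lem}\label{lemslab}
Uniformly in $a,\theta,\eta$ and $\phi$,
\[
\|Kb\|_\infty+\|K^\ast b\|_\infty\lesssim\delta^\nu,\qquad \int_\W|Kb|^2\,b\lesssim a\,\delta^{2+\nu},\qquad \int_\W|K^\ast b|^2\,b\lesssim a\,\delta^2 .
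\]
If $a=\theta=1$, then $\int_\W|K^\ast b|^2\,b\ge2c_0\delta^2$ for an absolute constant $c_0>0$.
\end{lem}

\begin{proof}
We have $Kb=q\ast\partial_yb$ and $K^\ast b=-q(-\,\cdot)\ast\partial_yb$, where
\[
\partial_yb=H'(y)\,\phi(\tau-H(y)).
\]
This function vanishes unless $\tau\in J:=[a-\delta,a+2\delta]$, and $\|\partial_yb\|_{L^1(\W)}\le a\delta$. Also $\|\partial_yb(\cdot,\tau)\|_{L^1(\mathbb T)}\le1$, because $b(\cdot,\tau)$ is monotone on each of two half circles. By \eqref{qest}, $|Kb|$ and $|K^\ast b|$ are at most $C\int_J|\tau-\tau'|^{-1/\alpha}\dd\tau'\lesssim\delta^\nu$.

Young's inequality gives $\|K^\ast b\|_2\le\|q\|_2\,a\delta$, which implies the third estimate. On the support of $b$ we have $\tau\le a+2\delta$, so there $Kb=(q\chi_{\tau\le3\delta})\ast\partial_yb$. Since $\|q\chi_{\tau\le3\delta}\|_2^2\lesssim\delta^\nu$ by \eqref{qest}, Young's inequality gives the second estimate too.

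Finally, let $a=\theta=1$ and $1/4\le\tau\le3/4$. Then $b(\cdot,\tau)=1$, and
\[
\int_{\mathbb T}K^\ast b(y,\tau)\sin y\dd y=\delta\int_\W e^{-(\tau'-\tau)}\sin^2y'\,\phi(\tau'-H(y'))\dd y'\dd\tau'\ge\frac{\delta}{2e^{2}} .
\]
Apply the Cauchy--Schwarz inequality in $y$ and integrate over these $\tau$.
\end{proof}

\subsection{The martingale model}
Fix a probability density $g\in\cC_c^\infty(\R^{n+1})$ and numbers $0<\eps<1\le A$. Let $N\ge16A$ be an integer, and take
\[
\delta:=\sqrt{A/N},\qquad 0<\eta\le\delta,\qquad \rho_0:=\|g\|_\infty .
\]
Fix a smooth $\varphi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Start with $\Psi_0:=g/\rho_0$ and $X_0:=0$. For $1\le k\le N$ define smooth functions on $\X_k$ by
\begin{gather*}
\Psi_k:=b_{a,\theta}(w_k)\quad\text{with}\quad a=\Psi_{k-1},\ \ \theta=\varphi(X_{k-1}/\eps),\\
U_k:=K\Psi_k,\qquad V_k:=K^\ast\Psi_k,\qquad X_k:=X_{k-1}+U_k .
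\end{gather*}
Thus the corrugation is switched off where $X_{k-1}$ is too large. We end with a flat step, $\Psi_{N+1}:=b_{\Psi_N,0}(w_{N+1})$. Each $\Psi_k$ has compact support, $0\le\Psi_k\le1$, and $\int\Psi_k\dd w_k=\Psi_{k-1}$.

Let $\PP$ be the probability measure on $\X_N$ with density $\rho_0\Psi_N$, and $\EE$ its expectation. Let $\EE_k$ be the conditional expectation given $(\ox,w_1,\dots,w_k)$. For a function $F$ on $\X_k$,
\begin{equation}\label{cond}
\EE_{k-1}F=\frac1{\Psi_{k-1}}\int_\W F\,\Psi_k\dd w_k\qquad\text{almost surely}.
\end{equation}
In the periodic coordinate of $w_k$, the function $\Psi_k$ is even and $U_k,V_k$ are odd. Hence $\EE_{k-1}U_k=\EE_{k-1}V_k=0$. Put
\[
\langle V\rangle:=\sum_{k=1}^N\EE_{k-1}V_k^2 .
\]

\begin{lem}\label{lemmodel}
If $N$ is large enough in terms of $\eps$ and $A$, then the following hold for all sufficiently small $\eta$.
\begin{enumerate}
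\item[1.] $|X_N|\le3\eps$ and $|V_k|\le1/2$ at every point of $\X_N$.
\item[2.] $\EE_{k-1}U_k^2\le1/N$ and $\EE_{k-1}V_k^2\lesssim A/N$.
\item[3.] $\PP(\langle V\rangle<c_0A)\le1/A$.
\item[4.] $\rho_0\int_{\supp\Psi_N}\Phi\le\EE\Phi+C(g,N)\,\eta\,\|\Phi\|_\infty$ for every bounded measurable $\Phi\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\delta\to0$ as $N\to\infty$. By Lemma \ref{lemslab}, for large $N$ we have $|U_k|\le\eps$ and $|V_k|\le1/2$. If $|X_{k-1}|\ge2\eps$, then $\theta=0$ and $U_k=0$. This gives 1 by induction. By \eqref{cond} and Lemma \ref{lemslab},
\[
\EE_{k-1}U_k^2\lesssim A\delta^\nu/N,\qquad \EE_{k-1}V_k^2\lesssim A/N,
\]
which gives 2. Moreover, by Doob's maximal inequality, for large $N$,
\begin{equation}\label{doob}
\PP\Big(\max_k|X_k|>\eps\Big)\le C\eps^{-2}A\delta^\nu\le\frac1{2A}.
\end{equation}

Let $S_k:=\supp\Psi_k$. By \eqref{bprop}, $|S_k|\le2|S_{k-1}|$, and
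\begin{equation}\label{supports}
\rho_0|S_k|\le1+\eta\rho_0|S_{k-1}|,\qquad \PP(\Psi_k\ne1)\le2\eta\rho_0|S_{k-1}|\qquad(1\le k\le N).
\end{equation}
The first inequality gives $\rho_0\int_{S_N}(1-\Psi_N)\le C(g,N)\eta$, which is 4. Suppose that $|X_k|\le\eps$ and $\Psi_k=1$ for all $1\le k\le N$. Then steps $2,\dots,N$ have $a=\theta=1$, so $\langle V\rangle\ge2c_0(N-1)\delta^2\ge c_0A$. For small $\eta$, \eqref{doob} and \eqref{supports} now give 3.
\end{proof}

Assume from now on that $N$ and $\eta$ are as in Lemma \ref{lemmodel}. A \emph{smooth martingale} is a sequence $f=(f_k)_{k=0}^N$ of bounded smooth functions on $\X_k$, with $f_0$ constant and
\[
\int f_k\Psi_k\dd w_k=f_{k-1}\Psi_{k-1}.
\]
Write $d_k:=f_k-f_{k-1}$ and $\|f\|:=(\EE f_N^2)^{1/2}$, and define
\[
Z_f:=\sum_{k=1}^NK(f_k\Psi_k),\qquad Z^\ast_f:=\sum_{k=1}^NK^\ast(f_k\Psi_k).
\]
These are the sums that Lemma \ref{lemmany} associates with $B=f_N\Psi_{N+1}$, since the flat step contributes nothing. The next lemma says that, up to bounded operators, they are paraproducts, as in the $T1$ theorem of David and Journ\'e \cite{DJ}.

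\begin{lem}\label{lempara}
For every smooth martingale $f$,
\[
\EE\Big|Z_f-\sum_{k=1}^N\EE_{k-1}(d_kV_k)\Big|\le2\|f\|,\qquad \EE\Big|Z_f^\ast-\sum_{k=1}^Nf_{k-1}V_k\Big|\le2\|f\| .
\]
\end{lem}

\begin{proof}
Put $D_k:=K(d_k\Psi_k)$ and $D_k^\ast:=K^\ast(d_k\Psi_k)$. Then
\[
Z_f=\sum_kf_{k-1}U_k+\sum_kD_k,\qquad Z_f^\ast=\sum_kf_{k-1}V_k+\sum_kD_k^\ast .
\]
Since $0\le\Psi_k\le1$ and $K$ is a contraction on $L^2(\W)$,
\[
\EE D_k^2\le\rho_0\int_{\X_k}D_k^2\le\rho_0\int_{\X_k}d_k^2\Psi_k^2\le\EE d_k^2 .
\]
By orthogonality, $\sum_k(D_k-\EE_{k-1}D_k)$ has $L^2(\PP)$ norm at most $\|f\|$. The same holds for $D_k^\ast$. By \eqref{cond} and duality on $\W$,
\[
\EE_{k-1}D_k=\EE_{k-1}(d_kV_k),\qquad \EE_{k-1}D^\ast_k=\EE_{k-1}(d_kU_k).
\]
The two remaining terms are controlled by $\EE_{k-1}U_k^2\le1/N$:
\[
\EE\Big(\sum_kf_{k-1}U_k\Big)^2\le\frac1N\sum_k\EE f_{k-1}^2\le\|f\|^2,\qquad \sum_k\EE|d_kU_k|\le\|f\|.\qedhere
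\]
\end{proof}

\subsection{Construction of the set}

\begin{lem}\label{lemblock}
Let $g\in\cC_c^\infty(\R^{n+1})$ be a probability density and $0<\eps<1$. There is a probability density $g'\in\cC_c^\infty(\R^{n+1})$, with support $E'\subset\supp g$, such that:
\begin{enumerate}
\item[1.] $\|\cP g'-\cP g\|_\infty\le4\eps$ and $\|g'\|_G\le\max\{6,\|g\|_G\}+\eps$.
\item[2.] $E'$ is covered by cubes of side at most $\eps$ with $\sum\ell(Q)^{n+1}\le3$.
\item[3.] $\gamma^\ast(E')\le\eps$.
\item[4.] $E'=F\cup F'$, where $F$ and $F'$ are compact, $\gamma(F)\le\eps$, and $F'$ is covered by cubes with $\sum\ell(Q)^{n+1}\le\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
The parameters are chosen in this order: $\lambda\ge1$ large in terms of $\eps$; $A\ge\lambda^2$ large in terms of $\eps$ and $\lambda$; $N$ as in Lemma \ref{lemmodel}; $\eta$ small; and finally the scales. Put $\kappa:=\lambda/\sqrt A\le1$, and consider the smooth martingales
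\[
Y_k:=\sum_{j=1}^kV_j,\qquad f_k:=\prod_{j=1}^k(1+\kappa V_j),\qquad Y_0=0,\quad f_0=1 .
\]
By Lemma \ref{lemmodel}, $\|Y\|\lesssim\sqrt A$, $f_N>0$ and $\|f\|\le e^{C\lambda^2}$. Define on $\X_N$
\[
\Phi_0:=1,\qquad\Phi_1:=(c_0A-Z_Y)^+,\qquad \Phi_2:=\Big|Z_f^\ast-\frac{f_N-1}\kappa\Big|,\qquad \Phi_3:=\chi_{f_N\ge1/2}.
\]
We claim that
\begin{equation}\label{means}
\EE\Phi_1\lesssim\sqrt A,\qquad \EE\Phi_2\le2e^{C\lambda^2},\qquad \EE\Phi_3\le\sqrt2\,e^{-c_0\lambda^2/16}+\frac1A .
\end{equation}
Indeed, Lemmas \ref{lempara} and \ref{lemmodel} give
\[
\EE\Phi_1\le\EE|Z_Y-\langle V\rangle|+c_0A\,\PP(\langle V\rangle<c_0A)\le2\|Y\|+c_0 .
\]
The second bound follows from Lemma \ref{lempara}, because $\kappa\sum_kf_{k-1}V_k=f_N-1$. For the third, use $\sqrt{1+r}\le1+r/2-r^2/16$ for $|r|\le1/2$. It gives $\EE_{k-1}\sqrt{1+\kappa V_k}\le\exp(-\kappa^2\EE_{k-1}V_k^2/16)$. By successive conditioning,
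\[
\EE\big(\sqrt{f_N}\,e^{\kappa^2\langle V\rangle/16}\big)\le1 .
\]
Markov's inequality and statement 3 of Lemma \ref{lemmodel} complete the proof of \eqref{means}.

We now pass to $\R^{n+1}$. Apply Lemma \ref{lemmany} to $B=\Psi_{N+1}$, for which $B_k=\Psi_k$. The function $g'':=\rho_{N+1}\Psi_{N+1}^\sharp$ is supported in $\supp g$, and
\begin{gather*}
\int g''=1+o(1),\qquad \|g''\|_G\le\max\{6,\|g\|_G\}+o(1),\\
\|\cP g''-\cP g\|_\infty\le\|X_N\|_\infty+o(1)\le3\eps+o(1).
\end{gather*}
So $g':=g''/\int g''$ satisfies 1 for sufficiently separated scales.

The $\Phi_i$ are upper semicontinuous. They are bounded independently of $\eta$, because $K$ and $K^\ast$ are bounded on $L^\infty(\W)$. By statement 4 of Lemmas \ref{lemmodel} and \ref{lemmany}, we can choose $\eta$, and then the scales, so that $\ell_{N+1}\le\eps$ and
\begin{equation}\label{transfer}
\int\Phi_i^\sharp\dd\sigma\le\sum_{Q\in\mathcal Q}\ell(Q)^{n+1}\sup_{Q\cap E'}\Phi_i^\sharp\le2\,\EE\Phi_i+\frac1A
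\end{equation}
for $0\le i\le3$ and all $\sigma\in\Sigma(E')$. The case $i=0$ gives 2, and also $\sigma(E')\le3$.

Next consider the test functions
\[
u:=\rho_{N+1}(Y_N\Psi_{N+1})^\sharp,\qquad v:=\rho_{N+1}(f_N\Psi_{N+1})^\sharp-g .
\]
We have $\EE|Y_N|\lesssim\sqrt A$ and $\EE|f_N|=1$. By statements 1 and 2 of Lemma \ref{lemmany}, we may also require of the scales that
\begin{equation}\label{tests}
\begin{aligned}
\|u\|_1&\lesssim\sqrt A,&\qquad \|\cP u-Z_Y^\sharp e_1\|_\infty&\le1,\\
\|v\|_1&\le3,&\qquad \|\cP^\ast v-(Z_f^\ast)^\sharp e_1\|_\infty&\le1 .
\end{aligned}
\end{equation}

To prove 3, let $\sigma\in\Sigma(E')$ satisfy $\|\cP^\ast\sigma\|_\infty\le1$. Then $|\int\cP u\dd\sigma|=|\int u\,\cP^\ast\sigma\dd\ox|\le\|u\|_1$. Since $c_0A\le Z_Y+\Phi_1$, estimates \eqref{means}--\eqref{tests} give
\[
c_0A\,\sigma(E')\le\|u\|_1+\sigma(E')+\int\Phi_1^\sharp\dd\sigma\lesssim\sqrt A .
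\]
Thus $\gamma^\ast(E')\lesssim A^{-1/2}$, which gives 3 for large $A$.

To prove 4, put $F:=E'\cap\{f_N^\sharp\le1/2\}$ and $F':=E'\cap\{f_N^\sharp\ge1/2\}$. These sets are compact, since the maps $w_k$ are continuous on $E'$. By \eqref{means} and \eqref{transfer} with $i=3$, the cubes of $\mathcal Q$ that meet $F'$ satisfy $\sum\ell(Q)^{n+1}\le\eps$ if $\lambda$ is large. Let $\sigma\in\Sigma(F)$ satisfy $\|\cP\sigma\|_\infty\le1$. Then $|\int\cP^\ast v\dd\sigma|\le\|v\|_1$. On $F$ we have $\frac1{2\kappa}\le-(Z_f^\ast)^\sharp+\Phi_2^\sharp$. Therefore
\[
\frac{\sigma(F)}{2\kappa}\le\|v\|_1+\sigma(F)+\int\Phi_2^\sharp\dd\sigma\lesssim e^{C\lambda^2}.
\]
Thus $\gamma(F)\lesssim\lambda e^{C\lambda^2}A^{-1/2}$, which gives 4 for large $A$.
\end{proof}

\begin{thm}\label{thmex}
Let $1/2<s\le1$. There is a non-removable compact set $E\subset\R^{n+1}$ with $0<\mathcal H^{n+1}_{p_s}(E)<\infty$ such that:
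\begin{enumerate}
\item[1.] $E^-:=\{(x,-t):(x,t)\in E\}$ is removable, and $\widetilde\Gamma_{\Theta^s,+}(E)=0$.
\item[2.] $E$ is the union of two compact sets of arbitrarily small capacity $\Gamma_{\Theta^s}$.
\item[3.] $E$ is the union of an $\mathcal H^{n+1}_{p_s}$-null set and an increasing sequence of removable compact sets.
\end{enumerate}
\end{thm}

\begin{proof}
Start with any probability density $g_0\in\cC_c^\infty(\R^{n+1})$. Both $\|\cP g_0\|_\infty$ and $\|g_0\|_G$ are finite. For $j\ge1$, obtain $g_j$ from $g_{j-1}$ by Lemma \ref{lemblock} with $\eps=2^{-j}$. Write $E_j=F_j\cup F_j'$ for its support, and let $E:=\bigcap_jE_j$.

The norms $\|\cP g_j\|_\infty$ and $\|g_j\|_G$ are bounded in $j$. A weak limit $\mu$ of a subsequence of the $g_j$ is therefore a probability measure on $E$ with $\|\mu\|_G<\infty$ and $\cP\mu\in L^\infty$. Hence $\gamma(E)>0$, and $E$ is not removable by Theorem \ref{thmpos}. The growth of $\mu$ gives $\mathcal H^{n+1}_{p_s}(E)>0$. Statement 2 of Lemma \ref{lemblock} gives $\mathcal H^{n+1}_{p_s}(E)<\infty$.

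If $\sigma^-$ is the time reflection of a measure $\sigma$, then $\cP\sigma^-(x,t)=-\cP^\ast\sigma(x,-t)$, because $\nabla_xP_s$ is odd in $x$. So $\gamma(E^-)=\gamma^\ast(E)\le\gamma^\ast(E_j)\to0$, and $E^-$ is removable by Theorem \ref{thmpos}. Also $\widetilde\Gamma_{\Theta^s,+}(E)\le\gamma^\ast(E)=0$. This proves 1.

We have $\gamma(E\cap F_j)\le2^{-j}$. The covering of $F_j'$ and the growth condition give $\gamma(E\cap F_j')\le2^{-j}$. Since $\Gamma_{\Theta^s}\approx\gamma$, statement 2 follows.

Finally, the compact sets $R_m:=\bigcap_{j\ge m}F_j\subset E$ increase with $m$. They are removable, because $\gamma(R_m)=0$. The set $E\setminus R_m\subset\bigcup_{j\ge m}F_j'$ is covered by cubes with $\sum\ell(Q)^{n+1}\le2^{1-m}$. Hence $\mathcal H^{n+1}_{p_s}(E\setminus\bigcup_mR_m)=0$, which proves 3.
\end{proof}

Theorems \ref{thmpos}, \ref{thmhalf} and \ref{thmsmall} make up the first theorem of the introduction. The statement on semi-additivity follows from Theorems \ref{thmhalf}, \ref{thmsmall} and \ref{thmex}.

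\begin{rem}
By \cite[Theorem 4.3]{H}, $\widetilde\Gamma_{\Theta^s,+}(E)$ is comparable to the supremum of $\sigma(E)$ over those $\sigma\in\Sigma(E)$ for which the singular integral with kernel $\nabla_xP_s$ has norm at most $1$ on $L^2(\sigma)$. For the set of Theorem \ref{thmex}, this operator is therefore unbounded on $L^2(\sigma)$ for every nonzero $\sigma\in\Sigma(E)$, although $\cP\mu$ is bounded. So the hypothesis on the adjoint cannot be dropped from the $T1$ theorem for this kernel.
\end{rem}

\end{document}
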